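\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\title{The integral Riemann-Roch-Grothendieck theorem\\ in Bott-Chern homology of complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{mythm}{Theorem}
\newtheorem{mylem}{Lemma}
\newtheorem{myprop}{Proposition}
\newtheorem{mycor}{Corollary}
\newtheorem{mydef}{Definition}
\newtheorem{myrem}{Remark}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}\def\bA{\mathbb{A}}\def\bB{\mathbb{B}}
\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}\def\sN{\mathsf{N}}
\def\dbar{\overline{\partial}}\def\eps{\epsilon}
\def\hK{\widehat{K}}\def\vK{\check{K}}\def\hH{\widehat{H}}\def\vH{\check{H}}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\cs}{cs}
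\DeclareMathOperator{\Td}{Td}\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\str}{str}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\id}{id}
\begin{document}
\maketitle

\begin{abstract}
We prove a Riemann-Roch-Grothendieck theorem with integral coefficients in Bott-Chern homology, for coherent sheaves and all proper holomorphic maps of finite-dimensional complex spaces. The spaces may be singular and non-compact, and the maps need not be projective. On manifolds, we obtain a formula without denominators in multiplicative K-theory, and we show that every universal relation predicted by the rational formula holds integrally.
\end{abstract}

All manifolds and complex spaces are Hausdorff, second countable and finite-dimensional. They are not assumed to be compact, connected or reduced. Except in Section 8, manifolds have pure dimension.

\section{Introduction}
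The integral Bott-Chern groups $H^{n,n}_{BC}(X,\Z)$ of a complex manifold were introduced by Schweitzer \cite{Sch}. They refine singular, Deligne and complex Bott-Chern cohomology at once. They have much torsion, for instance the torsion points of intermediate Jacobians, and a Riemann-Roch formula with rational coefficients says nothing about it.

Let $K_0X$ be the Grothendieck group of coherent sheaves on $X$. Wu \cite{Wu} shows that the rational Bott-Chern cohomology of compact manifolds satisfies the axioms of Grivaux \cite{Gri}. He deduces a Chern character on $K_0X$ and the Riemann-Roch-Grothendieck formula. This result has four restrictions: the coefficients are rational, the morphisms are projective, and the spaces are compact and smooth. The aim of this article is to remove all four.

We first recall what is known. For arbitrary maps of compact manifolds, the formula holds in Hodge cohomology (\cite{OTT}, see also \cite{CS}) and, by Bismut, Shen and Wei \cite{BSW}, in complex Bott-Chern cohomology. For complex spaces, Levy \cite{Lev} proved the analogue of the theorem of Baum, Fulton and MacPherson \cite{BFM} in topological K-homology. None of these theories detects intermediate Jacobians. With integral coefficients, Pappas \cite{Pap} treated projective morphisms of smooth quasi-projective varieties in characteristic zero, in the Chow ring.

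As in \cite{Pap}, put $T_j=\prod_p p^{\lfloor j/(p-1)\rfloor}$, and $T_j=1$ for $j<0$. This is the denominator of the Todd polynomial $\Td_j$ (Lemma 1.7.3 in \cite{Hir}). For $i,j\geq0$ one has $j!\mid T_j$ and $T_iT_j\mid T_{i+j}$. Let
$$\Phi_j=(\ch\cdot\Td)_j\in\Q[r,c_1,c_2,\ldots,c'_1,c'_2,\ldots],$$
where $\ch$ is written in the rank $r$ and the $c_i$, and $\Td$ in the $c'_i$. Then $T_j\Phi_j$ has integer coefficients. In expressions such as $(N\Phi_j)(\cF,TX)$, the polynomial is multiplied by $N$ before the classes are substituted.

For a complex space $Z$, we use the Borel-Moore version $H^{BC}_{k,k}(Z,\Z)$ of the Bott-Chern groups, defined in Section 8. For a manifold of dimension $n$ it is $H_{BC}^{n-k,n-k}(Z,\Z)$. Our main result is the following.

\begin{mythm}
On every complex manifold $X$ there are Chern classes $c_n:K_0X\to H^{n,n}_{BC}(X,\Z)$ which commute with pull-backs, satisfy the Whitney formula and extend those of vector bundles. Given $0\leq k\leq m$, there is a unique family of homomorphisms
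$$\tau^m_k:K_0Z\to H^{BC}_{k,k}(Z,\Z),$$
defined for all complex spaces $Z$ of dimension at most $m$, such that
\\
(1) $\tau^m_k(Rf_*\cF)=f_*\tau^m_k(\cF)$ for every proper holomorphic map $f$ between such spaces;
\\
(2) $\tau^m_k(\cF)=(T_{m-k}\Phi_{n-k})(\cF,TX)$ on a manifold $X$ of dimension $n$.
\\
These homomorphisms commute with restriction to open subsets, and $\tau^m_m(\cF)$ is the class of the $m$-dimensional cycle of $\cF$.
\end{mythm}

On manifolds we prove two more precise statements. The first has no denominators. It takes place in Karoubi's multiplicative K-theory $MK(X)$ \cite{Kar}, whose Gysin morphism $f_!$ is constructed from Thom classes in Section 2.

\begin{mythm}
There is a ring morphism $\alpha:K_0X\to MK(X)$ which commutes with pull-backs and takes a holomorphic vector bundle to its usual class. For every proper holomorphic map $f:X\to Y$ of complex manifolds,
$$\alpha(Rf_*\cF)=f_!\,\alpha(\cF).$$
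\end{mythm}

For the second, fix a relative dimension $d\in\Z$ and write $\ch\cdot\Td=\sum q_\mu\mu$, where $\mu$ runs over the monomials in $r,c_i,c'_i$. Take a variable $\kappa_\mu$ of degree $|\mu|-d$ whenever $|\mu|\geq d$. Let $P_0(\kappa)$ and $P_n(\kappa)$, $n\geq1$, be the rank and the Chern classes which correspond by Newton's formulas to $\ch_n=\sum_{|\mu|=n+d}q_\mu\kappa_\mu$. Put $Tf=TX-f^*TY$.

\begin{mythm}
Let $\Psi\in\Z[y_0,y_1,\ldots;\kappa_\mu]$ vanish under the substitution $y_n=P_n(\kappa)$. For every proper holomorphic map $f:X\to Y$ of complex manifolds, of relative dimension $d$, and every $\cF\in K_0X$, one has
$$\Psi\big(\mathrm{rank}\,Rf_*\cF,\ c_1(Rf_*\cF),\ldots;\ f_*\mu(\cF,Tf)\big)=0\quad\text{in }\textstyle\bigoplus_n H^{n,n}_{BC}(Y,\Z).$$
\end{mythm}

\begin{mycor}
If $N$ is divisible by $n!$ and by $T_{n+d}$, then
$$(N\ch_n)(Rf_*\cF)=f_*\big((N\Phi_{n+d})(\cF,Tf)\big)\quad\text{in }H^{n,n}_{BC}(Y,\Z).$$
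For no other multiple $N$ of $n!$ is the left side universally of the form $f_*Q(\cF,Tf)$ with $Q$ an integral polynomial, even for projective manifolds.
\end{mycor}

The same statements hold in integral Deligne cohomology. For compact manifolds, our rational Chern character is that of \cite{Wu}, by the uniqueness theorem of \cite{Gri}.

Let us describe the proof and its sources. We factor $f$ through its graph, and the main case is the projection $X\times Y\to Y$. For it we construct an analytic index in differential K-theory, in the manner of \cite{BS}, \cite{FL} and \cite{GL}, with relative traces as in \cite{GrL}. Two points are specific to our situation. First, we add to $\dbar+\dbar^*$ a term which lowers the degree. The operator is no longer self-adjoint, but its torsion form is exact, so that Bismut's local index argument \cite{Bis} applies without any K\"ahler condition. Second, on a non-compact manifold a coherent sheaf need not have a model of finite rank, and an identity in Deligne cohomology cannot a priori be checked on compact subsets. We therefore use models of unbounded rank and produce global transgression forms.

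The analytic index is identified with the Gysin morphism by testing it on the diagonal, an idea familiar from Hochschild homology \cite{Mar}. Theorem 3 then follows from Wilson's theorem on complex cobordism \cite{Wil}. The passage to singular spaces adapts the descent method of Fulton and Gillet \cite{FG} to locally finite filtrations.

The paper is organised as follows. Section two introduces the groups and their Gysin morphisms. Section three constructs $\alpha$ and the Chern classes. Section four treats closed immersions. Section five contains the analysis, and Section six proves Theorem 2. Section seven proves Theorem 3 and Corollary 1. Section eight completes the proof of Theorem 1.

\section{Bott-Chern cohomology and multiplicative K-theory}
In this section, we describe our groups by means of differential cohomology. The material is essentially known; for related Gysin morphisms see \cite{Ber}, \cite{FL} and \cite{HQ}.

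Forms and currents are complex valued. On a complex manifold, bidegree $(p,q)$ is said to have \emph{weight} $q-p$. For a form with values in operators on a $\Z$-graded space, we add the degree of the operator. The supertrace preserves weights. We denote by $\cW$ the forms, or the currents, of weight $\leq0$. In degrees $2n-1$ and $2n$ this is the step $F^n$ of the Hodge filtration. It is stable under products and under holomorphic pull-backs and push-forwards.

Let $M$ be an oriented manifold. Let $\vH^j(M)$ be the group of pairs $(\xi,\eta)$, where $\xi$ is a closed locally integral current of degree $j$ and $\eta$ a current of degree $j-1$, modulo the pairs $(d\xi',d\eta'-\xi')$ with $\xi'$ locally integral. Put $R(\xi,\eta)=\xi+d\eta$ and $a(\eta)=(0,\eta)$. The classes with smooth curvature $R$ form the ring $\hH^\bullet(M)$ of differential characters \cite{HLZ}, and $\ker R=H^{j-1}(M,\C/\Z)$. Proper push-forward and pull-back by submersions act on $\vH$, and commute in cartesian squares. On a complex manifold, the resolution of the Deligne complex by currents gives
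\begin{equation}\label{HD}
H^{2n}_D(X,\Z(n))=\{h\in\vH^{2n}(X):R(h)\in\cW\}/a(\cW).
\end{equation}
By the Dolbeault-Grothendieck lemma, one may equally use $\hH$ and smooth forms. This description respects products, pull-backs and Chern classes of holomorphic bundles (Sections 6 and 8 of \cite{Hao}).

After normalising signs and powers of $2\pi i$, the integral Bott-Chern complex of type $(n,n)$ is the fibre product over $\Z$ of the Deligne complex and its conjugate. The map $(c,u)\mapsto(c,u,\bar u)$ gives a morphism $H^{2n}_D(X,\Z(n))\to H^{n,n}_{BC}(X,\Z)$, cf.\ Lemma 9 in \cite{Wu}. It commutes with pull-backs and first Chern classes, and with push-forwards because integral currents are real. It is multiplicative, since the two Deligne products used in Section 3 of \cite{Wu} are related by a homotopy with no component in $\Z$. Thus it suffices to prove Theorem 3 in the groups \eqref{HD}.

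For superconnections we put $\ch(A)=\Str e^{-A^2}$ and $\cs(A_0,A_1)=-\int_0^1\Str(\dot A_te^{-A_t^2})dt$. The latter is independent of the path modulo exact forms. Components of degree $2n$ and $2n-1$ are tacitly divided by $(2\pi i)^n$.

The differential K-group with compact supports $\hK_c(M)$ has two kinds of generators. The first are $\Z/2$-graded bundles with connection which carry a parallel odd involution outside a compact set. The second are symbols $a(\eta)$, with $\eta$ a compactly supported odd form modulo exact ones. The relations are additivity, $[E,\nabla']-[E,\nabla]=a(\cs(\nabla,\nabla'))$, and $[E,\nabla]=0$ if the parallel involution is defined everywhere. The curvature is given by $R[E,\nabla]=\ch(\nabla)$ and $Ra(\eta)=d\eta$. One has
$$a(\eta)x=a(\eta\wedge R(x)),\qquad \mathrm{coker}\,a=K^0_c(M),\qquad \ker R=K_c^{-1}(M,\C/\Z),$$
and the homotopy formula $x|_1-x|_0=a(\int_0^1R(x))$ for a class on $M\times[0,1]$; see \cite{Kar} and Section 2 of \cite{FL}. In particular \emph{flat} classes, those with $R=0$, are homotopy invariant.

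For a manifold $M$ with a smooth map to $Y$, put
$$\hK(M/Y)=\varprojlim_B\hK_c(M|_B),\qquad \hK(M)=\hK(M/M),$$
where $B$ runs over generic compact domains exhausting $Y$. Forms and currents on $M/Y$ have, by convention, support proper over $Y$. If $M\to Y$ is proper, then $\hK(M/Y)=\hK(M)$. Adjoining the symbols $a(\eta)$ for currents $\eta$ gives a group $\vK(M/Y)$, in which $\hK(M/Y)$ consists of the classes with smooth curvature.

\begin{mydef}
For a complex manifold $M$ over $Y$, put
$$MK(M/Y)=\{x\in\hK(M/Y):R(x)\in\cW\}/a(\cW),\qquad MK(M)=MK(M/M).$$
\end{mydef}

Here too one may use $\vK$ and currents. There are natural Chern classes $\hat c_n:\hK(M)\to\hH^{2n}(M)$ which extend those of Cheeger and Simons, satisfy the Whitney formula, and have as curvature the Newton polynomial in $R(x)$ \cite{Bun}. The homotopy formula for $x+a(t\eta)$ shows that $\hat c_n(x+a(\eta))-\hat c_n(x)\in a(\cW)$ when $R(x),\eta\in\cW$. So we get
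\begin{equation}\label{cn}
c_n:MK(M)\to H^{2n}_D(M,\Z(n))\to H^{n,n}_{BC}(M,\Z).
\end{equation}

An \emph{orientation} of a smooth map $f:X\to M$ consists of two complex bundles $T^\pm$ with connections and a real isomorphism $TX\oplus T^-\cong f^*TM\oplus T^+$, up to common summands. We put $Tf=T^+-T^-$ and write $\Td_f$ for its Todd form. For holomorphic $f$ we use $T^+=TX$ and $T^-=f^*TM$ with Chern connections.

\begin{myprop}
An oriented map $f:X\to M$ over $Y$ has a Gysin morphism $f_!:\vK(X/Y)\to\vK(M/Y)$, lifting the topological one, with
$$R(f_!x)=f_*(\Td_f\wedge R(x)),\qquad f_!a(\eta)=a(f_*(\Td_f\wedge\eta)).$$
It is functorial, satisfies the projection formula, and on smooth classes commutes with transversal base change. Holomorphic maps induce Gysin morphisms on $MK$ with the same properties. If $i$ is the inclusion of the zero set of a transversal holomorphic section of a bundle $V$ on $M$, then
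\begin{equation}\label{koszul}
i_!1=\textstyle\sum_j(-1)^j[\Lambda^jV^*]\quad\text{in }MK(M).
\end{equation}
\end{myprop}
\begin{proof}
Let $\nu\to X$ be a Hermitian bundle with unitary connection. On its total space, $\Lambda\nu^*$ has the induced connection $\nabla$ and the odd endomorphism $\gamma_z=\iota_z+\iota_z^*$. Choose a connection $\nabla'$ equal to $\nabla$ near $X$ and commuting with $\gamma_z/|z|$ for $|z|\geq1$. Put
$$U_\nu=[\Lambda\nu^*,\nabla']+a\big(\lim_{t\to\infty}\cs(\nabla',\nabla'+t\gamma_z)\big).$$
The limit is a current with wave front set conormal to $X$, and $R(U_\nu)=\Td(\nu)^{-1}\delta_X$ (\cite{MQ}, \cite{BGS}, Section 4 of \cite{FL}). We have $U_{\nu\oplus\nu'}=U_\nu U_{\nu'}$. Indeed the difference is a natural flat class, and by the Thom isomorphism there are no non-zero flat classes over a product of Grassmannians.

Lift $f$ to a closed embedding $X\to M\times\C^\ell$ with $\ell$ large. The normal bundle $\nu$ is complex, with $\nu\oplus T^+\cong\C^\ell\oplus T^-$. This gives a Chern-Simons form $\sigma$ with $d\sigma=\Td_f-\Td(\nu)^{-1}$. Identify $\nu$ with a thin tubular neighbourhood and set
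$$f_!x=\int_{\C^\ell}U_\nu\cdot x+a\big(f_*(\sigma\wedge R(x))\big).$$
The integral is defined, through Bott periodicity, by $\int(y\times U_{\C^\ell}+a(\eta))=y+a(\int\eta)$. The first two formulas follow.

A path of auxiliary choices gives a class on $M\times[0,1]$ whose curvature is pulled back from $M$. It differs from a pulled-back class by a flat class, so its two ends agree. Hence the usual proofs, by isotopy and multiplicativity of Thom classes, give independence of the choices, functoriality, the projection formula and base change. In the last one, currents are pulled back using the wave front condition.

If $f$ is holomorphic, then $\Td_f$ and the transgression between two choices of Chern connections lie in $\cW$. So $f_!$ descends to $MK$. Base change descends too, because the Dolbeault-Grothendieck lemma holds for currents with a prescribed wave front set.

By base change, it suffices to prove \eqref{koszul} for the zero section of $V$. Forgetting supports, $U_V=[\Lambda V^*,\nabla]+a(\lim\cs(\nabla,A_t))$, where $A_t=\nabla+t\gamma_z$. Place $\Lambda^jV^*$ in degree $-j$ and let $\sN$ be the degree operator. Then $A_t^2$ has weight $0$, the operators $\iota_z$ and $\iota_z^*$ have weights $1$ and $-1$, and $[\sN,A_t]=t(\iota_z-\iota_z^*)$. For any superconnection,
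\begin{equation}\label{number}
\Str([\sN,A]e^{-A^2})=-d\Str(\sN e^{-A^2}).
\end{equation}
So the components of weight $1$ and $-1$ of the transgression agree modulo exact currents. This proves \eqref{koszul}.
\end{proof}

\section{Chern classes of a coherent sheaf}
In this section, we construct $\alpha$ on an arbitrary complex manifold $M$.

A \emph{cohesive module} is a $\Z$-graded smooth bundle $E$ of finite rank, with an operator $A''=v_0+\nabla''+v_2+\cdots$ of degree one and square zero on $\cA^{0,\bullet}(E)$ which satisfies the Leibniz rule for $\dbar$. Morphisms are $\cA^{0,\bullet}$-linear. The homotopy category of cohesive modules is equivalent to that of perfect complexes whose local free resolutions have uniformly bounded ranks and degrees (\cite{Blo} and Theorem 8.3 in \cite{CHL}). These include the restriction of any $\cF\in D^b_{coh}(M)$ to a relatively compact open set. Pull-backs, tensor products and $\mathcal{H}om$ of cohesive modules compute the derived functors \cite{BSW}. In particular, $E$ is acyclic if and only if $v_0$ is exact.

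Let $C$ be the complex $\C\to\C$ in degrees $0,1$, with differential $v=1$, and put $\gamma=v+v^*$. The \emph{cone} on a bundle with superconnection $(W,A_W)$ is $(W\otimes C,A_W\otimes1+1\otimes\gamma)$. It is \emph{trivial} if $W$ is trivial and $A_W=d$. The odd involution $i(v-v^*)$ supercommutes with these superconnections, so their forms $\ch$ and $\cs$ vanish. If $(E,A)$ is a cone outside a compact set, we put
$$[E,A]=[E,\nabla]+a(\cs(\nabla,A))\in\hK_c(M),$$
where $\nabla$ comes from $W$ at infinity and the involution is $\gamma$. This class is zero if $(E,A)$ is a cone everywhere.

\begin{mydef}
A model of $\cF\in D^b_{coh}(M)$ consists of an open covering $\Omega_0\subset\Omega_1\subset\cdots$ of $M$, cohesive modules $E_k$ and $W_k$ on $\Omega_k$ with
$$E_0=0,\qquad E_{k+1}|_{\Omega_k}=E_k\oplus(W_k\otimes C),$$
and an isomorphism $\varinjlim\cA^{0,\bullet}(E_k)\cong\cF$ in the derived category. Its support is $M\smallsetminus\Omega_0$. An adapted superconnection is a compatible system of superconnections $A=A''+A'$ on the $E_k$, with $A'$ of weight $\leq-1$, which are cone superconnections on the $W_k\otimes C$.
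\end{mydef}

The set $\Omega_0$ may be empty, and the components of $M$ are treated separately. Adapted superconnections exist after shrinking the $\Omega_k$. Indeed, choose one on each $E_k$ and each $W_k$, average with a locally finite partition of unity $(\rho_k)$, and replace $\Omega_k$ by the complement of $\bigcup_{j>k}\mathrm{supp}\,\rho_j$. This enlarges the support arbitrarily little. We obtain compatible metrics, splittings and contractions in the same way.

\begin{mylem}
If the support of $\cF$ is proper over $Y$, then $\cF$ has a model with support proper over $Y$ in which all cones are trivial.
\end{mylem}
\begin{proof}
Call a cohesive module \emph{normal} if $E^i$ is stably trivial for $i\neq0$. For any smooth bundle $W$ with a $(0,1)$-connection $\nabla$, the bundle $W\oplus W[-1]$ with the operator $\left(\begin{smallmatrix}\nabla&-\nabla^2\\1&-\nabla\end{smallmatrix}\right)$ is an acyclic cohesive module. Adding such modules, from both ends towards degree $0$, makes any module normal.

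Let $Z$ be acyclic and normal. Write $Z^i=W^i\oplus v_0W^{i-1}$. By induction from both ends, all $W^i$ are stably trivial. After adding a trivial cone they have frames $(w)$, and the sections $w,A''w$ form a basis over $\cA^{0,\bullet}$. So $Z$ becomes isomorphic to a trivial cone after adding one.

Let $\phi:E\to E'$ be a homotopy equivalence of normal modules. The injection $E\to E'\oplus\Cone(\id_E)$ is split as a map of graded modules and has contractible cokernel. Hence $E\oplus Z\cong E'\oplus Z'$ with $Z,Z'$ acyclic. We may assume that $Z'$ is normal, and then so is $Z$. Thus $\phi$ is induced by an isomorphism after adding trivial cones to both sides.

Now assume $M$ connected and exhaust it by connected relatively compact open sets $U_k$. Put $\Omega_0=M\smallsetminus\mathrm{supp}\,\cF$ and $\Omega_{k+1}=\Omega_k\cup U_{k+1}$. Suppose that $E_k$ is constructed and normal. Choose a normal module representing $\cF$ on $U_{k+1}$, and glue it to $E_k$ after adding trivial cones. Make the result normal by adding an acyclic module. The latter is normal on $\Omega_k$, so we may assume that it is a trivial cone there. This gives $E_{k+1}$.

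The isomorphisms with $\cF$ glue by the Mayer-Vietoris sequence, and pass to the limit by the Milnor sequence. Finally, the modules obtained are locally free over $\cA^{0,\bullet}$. Compatible splittings of their reductions modulo $\cA^{0,>0}$ turn the identifications into maps of bundles.
\end{proof}

Take a model with support proper over $Y$. For compact $B\subset Y$ we have $M|_B\subset\Omega_k$ for large $k$, and $[E_k,A]\in\hK_c(M|_B)$ does not depend on $k$. Since $A^2$ has weight $\leq0$, we obtain a class $\alpha(\cF)\in MK(M/Y)$.

\begin{myprop}
The class $\alpha(\cF)$ depends only on $\cF$. It is additive in distinguished triangles and commutes with the pull-backs that respect the support conditions. The map $\alpha:K_0M\to MK(M)$ is a ring morphism.
\end{myprop}
\begin{proof}
Two adapted superconnections differ in weight $\leq-1$, so their transgression lies in $\cW$.

We show that an acyclic model has class zero. Choose a bundle map $h$ of degree $-1$ with $[v_0,h]=1$, equal to $v^*$ on the cones. Replacing $h$ by $hv_0h$, we have $h^2=0$. Let $A$ be any compatible system of superconnections with $[A_{[0]},h]=1$, where $A_{[j]}$ denotes the component of form degree $j$. Then
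$$(A+th)^2=t+A^2+t[A-A_{[0]},h],$$
and the last term has positive form degree. So $\eta(A)=\lim_{t\to\infty}\cs(A,A+th)$ exists, the cones do not contribute to it, and $[E,A]+a(\eta(A))$ is flat. This class is therefore independent of $A$. In the same way as $h$, choose $v_1$ with $v_1^2=0$ and $[v_1,h]=1$, equal to $v$ on the cones. For $A=\nabla+v_1+h$, with $\nabla$ commuting with $v_1$ and $h$, the whole model is a cone and the class vanishes. For an adapted $A$ with $A_{[0]}=v_0+h$, we get $[E,A]=-a(\eta(A))\in a(\cW)$.

Let $E,E'$ be models of $\cF,\cF'$. The complex $\varinjlim\mathcal{H}om(E_k,E'_k)$, where maps are extended by zero on the cones, consists of fine sheaves and represents $R\mathcal{H}om(\cF,\cF')$. The latter has support proper over $Y$. Hence each morphism $\cF\to\cF'$ is represented by a closed section $\phi$ with support proper over $Y$. After shrinking the $\Omega_k$, the mapping cone of $\phi$ is a model. With the triangular superconnection its class is $[E']-[E]$, because scaling $\phi$ has zero transgression. This gives both independence of the model and additivity. Finally, pull-backs and tensor products of models are models.
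\end{proof}

We define $c_n(\cF)=c_n(\alpha(\cF))$ by \eqref{cn}. This proves the first assertion of Theorem 1.

\section{Transformation under closed immersions}
In this section, we apply the classical deformation to the normal cone (Chapter 15 of \cite{Fu}).

\begin{myprop}
Let $i:X\to M$ be a closed immersion of complex manifolds over $Y$, with $X$ proper over $Y$. Then $\alpha(i_*\cF)=i_!\alpha(\cF)$ in $MK(M/Y)$.
\end{myprop}
\begin{proof}
Let $p:P\to X$ be the projective completion of the normal bundle and $s$ its zero section. Then $s(X)$ is the zero set of a transversal section of a vector bundle. The Koszul resolution, \eqref{koszul} and the projection formula give
$$\alpha(s_*\cF)=p^*\alpha(\cF)\cdot s_!1=s_!\alpha(\cF).$$

Let $\cM$ be the blow-up of $M\times\PP^1$ along $X\times\{\infty\}$, with its projection $q:\cM\to M$ and the immersion $J:X\times\PP^1\to\cM$. The fibre over $0$ is $j_0:M\to\cM$. The fibre over $\infty$ is the sum of two smooth divisors $j_1:P\to\cM$ and $j_2:\tilde M\to\cM$. Put
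$$\delta=\alpha(J_*\mathrm{pr}_1^*\cF)-J_!\alpha(\mathrm{pr}_1^*\cF)\in MK(\cM/Y).$$
The map $J$ is transversal to $j_0$ and $j_1$, and its image misses $\tilde M$. So $j_0^*\delta=\alpha(i_*\cF)-i_!\alpha(\cF)$ and $j_1^*\delta=j_2^*\delta=0$. Since $\cO(-M)\cong\cO(-P)\otimes\cO(-\tilde M)$, formula \eqref{koszul} gives $j_{0!}1=j_{1!}1+[\cO(-P)]\,j_{2!}1$. Multiplying by $\delta$ we get $j_{0!}j_0^*\delta=0$. We conclude by applying $q_!$, as $qj_0=\id$.
\end{proof}

\section{The analytic index of a product}
In this section, $X$ is a complex manifold of dimension $n$, $B$ is a compact real manifold with corners, and $\pi:X\times B\to B$ is the projection.

Fix a complete Hermitian metric on $X$ whose Riemann curvature and fundamental form $\omega$ have bounded covariant derivatives of all orders. To get one, multiply a complete metric by $u^{-2}$, where $u=\sum\eps_j\chi_j$, $(\chi_j)$ is a partition of unity with compact supports, and $\eps_j>0$ decreases fast enough.

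Let $\Lambda=\Lambda^{0,\bullet}T^*X$ and $D=\dbar+\dbar^*$. We scale the Riemannian metric so that $D$ is of Dirac type. The Clifford action $c$ of a $(p,q)$-form has degree $q-p$, and $(0,q)$-forms act by exterior product. By Section 2 of \cite{Bis}, $D=D^c+\kappa_0\,c(\dbar\omega-\partial\omega)$, where $D^c$ is the spin$^c$ Dirac operator and $\kappa_0$ a universal constant. Put $H=\kappa_0\,d\omega$ and $\Theta=2\kappa_0\,c(\partial\omega)$. Then
\begin{equation}\label{DH}
D^H:=D^c+c(H)=D+\Theta=\dbar+(\text{an operator of degree }-1).
\end{equation}
Let $\nabla^H_i=\nabla_i+c(\iota_iH)$ in an orthonormal frame. As $dH=0$, the Lichnerowicz formula of Section 1 of \cite{Bis} reads
\begin{equation}\label{lich}
(D^H)^2=-\textstyle\sum_i(\nabla^H_i)^2+c(\text{twisting curvature})+(\text{a function}).
\end{equation}
The identities that we take from \cite{Bis} are polynomial in $H$, so they hold for complex $H$.

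Let $E$ be a graded bundle on $X\times B$, identified with $\pi^*W\otimes C$ outside a compact set, and let $V$ be a graded bundle on $B$. (If $X$ is disconnected, $W$ may depend on the component, and we discard the components which miss the compact set.) Let $\cH$ be the bundle with fibres $L^2(X,\Lambda\otimes E_b)\oplus V_b$. Locally on $B$ we trivialise these data along $B$. Let $D_E$ be $D$ coupled to a unitary connection which is trivial at infinity, extended by zero on $V$. By completeness it is self-adjoint. It defines Sobolev spaces $\cH^k$, on which $\Theta$ and the degree operators are bounded by our choice of metric.

\begin{mydef}
A superconnection $\bA$ on $\cH$ is admissible if locally $\bA=d+\eps D_E+\beta$, where $\beta$ is a form on $B$ with values in sums of bundle endomorphisms and smooth compactly supported kernels, and if outside a compact set it agrees with
$$\bA_\infty=\nabla^W+\eps D+\lambda\Theta+\varrho\gamma.$$
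Here $\eps>0$, $\varrho>0$ and $\lambda$ are smooth functions on $B$. It is invertible if $\lambda=0$ and $\bA_{[0]}$ is invertible and self-adjoint, for some metrics on $V$ and $E$ which come from $W$ at infinity.
\end{mydef}

Blocks involving $V$ count as kernels. Admissible superconnections form a convex set. We regard $\bA_\infty$ as defined over all of $X$. If $\lambda=0$, then $(\bA_{\infty})_{[0]}^2\geq\varrho^2$, so $\bA_{[0]}$ is Fredholm.

Let $G$ be the identity, a degree operator $\sN$, or a linear combination of $[\sN,\bA]$ and derivatives of $\bA$ in parameters. Let $G_\infty$ be its counterpart for $\bA_\infty$. We define $\Str(Ge^{-\bA^2})$ as the supertrace of the block of $V$, plus
\begin{equation}\label{str}
\int_X\Big(\str\,(Ge^{-\bA^2})(x,x)-\str\,(G_\infty e^{-\bA_\infty^2})(x,x)\Big)dx.
\end{equation}
A summand on which $\bA=\bA_\infty$ contributes zero.

\begin{mylem}
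This defines a smooth form on $B$. The form $\ch(\bA)$ is closed, and \eqref{number} holds. If $\bA$ is invertible and $\bA^t=\sum_jt^{1-j}\bA_{[j]}$, then the corresponding forms for $\bA^t$ decay exponentially as $t\to\infty$.
\end{mylem}
\begin{proof}
We have $\bA^2=\eps^2D_E^2+L$ with $L:\cH^{k+1}\to\cH^k$ bounded. The Volterra series defines $e^{-s\bA^2}:\cH^k\to\cH^{k+j}$, of norm $O(s^{-j/2})$ for $s\leq1$, and the same holds for its derivatives along $B$. Multiplication by a compactly supported function is of trace class from $\cH^{k+2n+1}$ to $\cH^k$.

Let $\psi$ be a function on $X$, equal to $1$ outside a compact set and supported where $\bA=\bA_\infty$. Then
\begin{equation}\label{duh}
\psi e^{-\bA^2}-e^{-\bA_\infty^2}\psi=\int_0^1e^{-s\bA_\infty^2}[\bA_\infty^2,\psi]e^{-(1-s)\bA^2}ds.
\end{equation}
The commutator has compact support, and one of the two times is at least $1/2$. So \eqref{duh} is of trace class from $\cH^0$ to $\cH^1$, with its derivatives along $B$. A trace class operator with continuous kernel has an integrable diagonal. Hence the difference of the kernels in \eqref{str} is integrable at infinity.

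Let $G$ be $1$ or $\sN$. By completeness there are compactly supported functions $\chi_j\to1$ with $d\chi_j\to0$ uniformly. For the ordinary supertrace,
$$d\Str(\chi_jGe^{-\bA^2})=\Str([\bA,\chi_jG]e^{-\bA^2}).$$
Subtract the same identity for $\bA_\infty$. By the integrability just proved, the term containing $d\chi_j$ tends to zero. This gives the second assertion.

Finally, $(\bA^t)^2$ is $t^2\bA_{[0]}^2$ plus terms of positive form degree, of order at most one and of polynomial growth in $t$. The Volterra expansion in these terms is finite, and $\bA_{[0]}^2$ and $(\bA_\infty)_{[0]}^2$ have a positive lower bound. So all the trace norms above are $O(e^{-ct^2})$ for some $c>0$.
\end{proof}

Applying the lemma on $B\times[0,1]$ and $B\times[0,1]^2$ gives the usual properties of $\cs$. For invertible $\bB$, put $\eta(\bB)=\lim_{t\to\infty}\cs(\bB,\bB^t)$, computed along the path $\bB^t$. Then $d\eta(\bB)=-\ch(\bB)$.

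\begin{mylem}
An admissible superconnection has a class $\ind(\bA)\in\hK(B)$ with curvature $\ch(\bA)$. It is natural in $B$, additive, and compatible with sums and tensor products with bundles with connection on $B$. Moreover
$$\ind(\bA')-\ind(\bA)=a(\cs(\bA,\bA')),\qquad \ind(\bB)=-a(\eta(\bB))\ \text{ if $\bB$ is invertible.}$$
\end{mylem}
\begin{proof}
Let $Q$ be an odd self-adjoint Fredholm family of the above kind. Add a trivial even bundle $U$, with a map to compactly supported smooth sections, so that $Q^+$ becomes surjective. Then add an odd copy of the kernel bundle, with the projection onto it, cut off outside a large compact set. The resulting self-adjoint family is invertible. So there are a graded bundle with connection $(V',\nabla)$ and an invertible $\bB$ on $\cH\oplus V'$. Put
$$\ind(\bA)=-[V',\nabla]-a\big(\cs(\bA\oplus\nabla,\bB)+\eta(\bB)\big).$$
The curvature is $\ch(\bA)$, and adding a cone to $V'$ changes nothing.

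Given two choices, both bundles $V'$ represent minus the index in $K^0(B)$. After adding cones, we may assume that they are equal. Join the two operators $\bB_{[0]}$ linearly, and apply the above procedure on $B\times[0,1]$ with a map from $U$ which vanishes near the ends. This gives a choice on $B\times[0,1]$ which restricts to the given ones plus cones. By the homotopy formula, $\ind(\bA)$ is well defined. The variation formula follows from the homotopy formula too, and the other properties are then clear.
\end{proof}

Let $A$ be a superconnection on $E$ which is the cone on $\pi^*(W,\nabla^W)$ at infinity. Write $A=\nabla+\sum_j\beta_j$, where $\nabla=\nabla_X+\nabla_B$ is a connection and $\beta_j$ has degree $j$ along $X$. For a constant $\eps>0$, consider the admissible superconnection
$$\bA_\eps=\nabla_B+\eps D^H_\nabla+\textstyle\sum_j\eps^jc(\beta_j).$$
The next lemma combines the local index theorems of \cite{Bis} and \cite{Kah}.

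\begin{mylem}
As $\eps\to0$, the forms $\Str(Ge^{-\bA_\eps^2})$, for $G=1$, $\partial_\eps\bA_\eps$, $\sN$ or $[\sN,\bA_\eps]$, have asymptotic expansions in integer powers of $\eps$, in the $C^\infty$ topology. There is a closed even form $\vartheta\in\cW$ on $X$, depending only on the metric, such that
$$\lim_{\eps\to0}\ch(\bA_\eps)=\pi_*(\vartheta\wedge\ch(A)).$$
\end{mylem}
\begin{proof}
For the Sobolev norms defined by $\eps D_E$, the bounds on $e^{-s\bA_\eps^2}$ are uniform in $\eps\leq1$. The commutator of $\bA_\eps^2$ with a cut-off function is $O(\eps)$ and of order one. Iterating Duhamel's formula with nested cut-offs shows that $\chi e^{-s\bA_\eps^2}\chi'=O(\eps^\infty)$ between any two Sobolev spaces, if $\chi,\chi'$ have disjoint supports and are constant at infinity. By \eqref{duh}, the integral \eqref{str} outside a fixed compact set is $O(\eps^\infty)$. The problem is thus local, and we use Getzler's method (Chapter 4 of \cite{BGV}).

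Take normal coordinates $x=\eps z$ at a point, and trivialise $\Lambda$ and $E$ radially by $\nabla^H$ and $\nabla$. The connection form of $\nabla^H$ has Clifford degree at most two, so this trivialisation respects the Clifford filtration. Expand $\bA_\eps^2\sim\sum_j\eps^jL_j$. Here $L_0$ is $-\sum\partial_{z_i}^2$ plus a constant of Clifford degree zero. Duhamel's formula about $L_0$ gives the expansion $\eps^{-2n}\sum_j\eps^jk_j$ of the heat kernel on the diagonal, where $k_j$ is a finite sum of Volterra terms in $L_{j_1},\ldots,L_{j_s}$ with $j_1+\cdots+j_s=j$. The derivatives of the kernel expand likewise. This proves the first assertion.

We claim that $L_j$ has Clifford degree at most $j$. Modulo endomorphisms of Clifford degree at most $j-1$,
$$[D^H_\nabla,c(\beta_j)]\equiv c(\nabla_X\beta_j)-2\textstyle\sum_ic(\iota_i\beta_j)\nabla^H_i.$$
Indeed, replacing $\nabla_i$ by $\nabla_i^H$ creates the term $2\sum c(\iota_i\beta_j)c(\iota_iH)$, which cancels the leading term $-2\sum c(\iota_iH\wedge\iota_i\beta_j)$ of $[c(H),c(\beta_j)]$. In $\eps\nabla_i^H$, the coefficient of $\eps^l$ has Clifford degree at most $l$. With \eqref{lich}, this proves the claim. It also shows that the terms $\eps^{j+1}c(\iota_i\beta_j)\nabla^H_i$ do not contribute to the top Clifford symbols.

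The sum of the degree $j$ symbols of the $L_j$ is therefore $\mathcal{L}+A^2$, where $\mathcal{L}$ is the harmonic oscillator obtained for the trivial line bundle. Its coefficients are scalar even forms, so it commutes with $A^2$. It follows that $k_j$ has Clifford degree at most $j$, and that the sum of the top symbols is $e^{-\mathcal{L}}(0,0)\wedge e^{-A^2}$. The supertrace on $\Lambda$ vanishes in Clifford degree less than $2n$. We get the limit formula, with $\vartheta$ the normalised form $e^{-\mathcal{L}}(0,0)$; the term at infinity contributes zero because it is a cone.

By Mehler's formula and the curvature symmetry for $dH=0$ (Section 1 of \cite{Bis}), $\vartheta$ is the $\hat A$-form of the connection with opposite torsion, times $e^{c_1(X)/2}$. So it is closed. By \eqref{DH}, $(D^H)^2$ does not raise the degree, and neither do its heat coefficients. Hence $\vartheta\in\cW$.
\end{proof}

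Let $\zeta(A)$ be the constant term in the expansion, in powers of $\eps$ and $\log\eps$, of
$$\cs(\bA_1,\bA_\eps)=\int_\eps^1\Str(\partial_s\bA_s\,e^{-\bA_s^2})ds.$$

\begin{myprop}
There is a $\hK(B)$-linear morphism $\pi_{an}:\hK_c(X\times B)\to\hK(B)$, natural in $B$, with
$$\pi_{an}[E,A]=\ind(\bA_1)+a(\zeta(A)),\qquad\pi_{an}a(\eta)=a(\pi_*(\vartheta\wedge\eta)),$$
and $R(\pi_{an}x)=\pi_*(\vartheta\wedge R(x))$.
\end{myprop}
\begin{proof}
The class $I(A)=\ind(\bA_1)+a(\zeta(A))$ is natural and additive. By Lemma 4 its curvature is $\pi_*(\vartheta\wedge\ch(A))$. The homotopy formula gives $I(A')-I(A)=a(\pi_*(\vartheta\wedge\cs(A,A')))$.

Suppose that $E$ is a cone everywhere. Then $\bA_1$ is joined to an invertible superconnection whose component of degree zero is $\gamma$ plus a twisted $D$. All superconnections involved supercommute with $i(v-v^*)$, so $I(A)=0$.

These are the relations of $\hK_c(X\times B)$, in whose presentation one may use only bundles which are trivial at infinity, by adding complements. So $\pi_{an}$ is well defined. Linearity follows from Lemma 3 and the curvature formula.
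\end{proof}

Passing to the limit, and keeping the same formula for $a(\eta)$, we obtain $\pi_{an}:\vK(X\times Y/Y)\to\vK(Y)$ for every manifold $Y$. If $Y$ is complex, it descends to $MK$ because $\vartheta\in\cW$.

\section{Transformation under projections}
In this section, we compare $\pi_{an}$ first with the direct image of sheaves and then with the Gysin morphism. Let $X,Y$ be complex manifolds and $\pi:X\times Y\to Y$ the projection.

\begin{myprop}
If $\cG\in D^b_{coh}(X\times Y)$ has support proper over $Y$, then $\pi_{an}\alpha(\cG)=\alpha(R\pi_*\cG)$ in $MK(Y)$.
\end{myprop}
\begin{proof}
By Grauert's theorem, $R\pi_*\cG\in D^b_{coh}(Y)$. By Lemma 1, choose models $(E,A)$ of $\cG$ and $(V,A_V)$ of $R\pi_*\cG$ with trivial cones. Choose metrics and $(1,0)$-connections which are standard on the cones. As in Proposition 2, represent the adjunction $\pi^*R\pi_*\cG\to\cG$ by a closed morphism $\phi:\pi^*V\to E$ with support proper over $Y$.

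Over a compact domain $B\subset Y$ we use $E_k$ and $V_k$ with $k$ large. On $\cH=L^2(X,\Lambda\otimes E)\oplus V[1]$, the mapping cone of $\phi$ defines an operator $\bB''$ of weight one and square zero. Let $\delta$ be its component of form degree zero on $Y$, and put
$$\bB=\bB''+\delta^*+\nabla^{1,0}_Y.$$
This superconnection is admissible. We claim that it is invertible.

At $y\in Y$, the map from $V_y$ to the compactly supported Dolbeault complex of $E|_{X\times\{y\}}$ is the base change morphism $Li_y^*R\pi_*\cG\to R\Gamma(X,Li_y^*\cG)$. It is a quasi-isomorphism, by the projection formula applied to the Koszul resolution of $y$. So $\delta$ is exact on compactly supported smooth sections. Now let $s$ be in the kernel of the Fredholm operator $\delta+\delta^*$. It lies in every $\cH^k$, and $\delta s=\delta^*s=0$. With $\psi$ as in \eqref{duh}, $[\delta,\psi v^*]=1$ at infinity. Hence $s-\delta(\psi v^*s)$ is closed with compact support. So $s\in\delta\cH^1$, and $s=0$. This proves the claim.

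By Lemma 3 and Proposition 4,
\begin{equation}\label{comp}
\pi_{an}[E,A]-[V,A_V]=a\big(\zeta(A)-\cs(\bA_1\oplus A_{V[1]},\bB)-\eta(\bB)\big)\quad\text{in }\hK(B).
\end{equation}
We show that each of the three forms is, modulo exact forms, an explicit form in $\cW$. Each superconnection below is the sum of an operator of weight one and square zero, and of terms of weight $\leq-1$. So its square and its heat operator have weight $\leq0$.

Let $\sN$ be the degree operator of $\Lambda$. By \eqref{DH}, the part of weight one of $\bA_\eps$ is $\eps^{\sN}A''\eps^{-\sN}$. Thus $\partial_\eps\bA_\eps-\eps^{-1}[\sN,\bA_\eps]$ has weight $\leq-1$. By \eqref{number}, we may use it in place of $\partial_\eps\bA_\eps$ in $\zeta(A)$.

For the second form, we first add $t\phi$ to $\bA_1\oplus A_{V[1]}$, for $0\leq t\leq1$. The transgression is zero, since the superconnection is triangular. We then go linearly to $\bB$, which changes only terms of weight $\leq-1$.

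For the third form, let $\sN$ be the total degree operator of $\cH$. The part of weight one of $\bB^t$ is $t^{\sN}\bB''t^{-\sN}$. So we may replace $\partial_t\bB^t$ by $\partial_t\bB^t-t^{-1}[\sN,\bB^t]$, which has weight $\leq-1$.

Increasing $k$ adds trivial cones. These are constant families over $B$, so they contribute nothing to odd forms. Hence the three explicit forms are independent of $k$ and compatible with enlarging $B$. They define one form $\eta\in\cW$ on all of $Y$, and \eqref{comp} gives $\pi_{an}[E,A]-[V,A_V]=a(\eta)$ in $\hK(Y)=\varprojlim\hK(B)$.
\end{proof}

\begin{myprop}
One has $\pi_{an}=\pi_!$ on $MK(X\times Y/Y)$.
\end{myprop}
\begin{proof}
Let $\Delta:X\to X\times X$ be the diagonal, where the second factor is the base. Put $u=\pi_{an}(\Delta_!1)$. Its curvature $\vartheta\wedge\Td(TX)^{-1}$ is smooth, so $u\in\hK(X)$. For any real base $B$, define
$$\theta(x)=\pi_{an}(x)-\pi_!(\mathrm{pr}_1^*u\cdot x).$$
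Then $R\circ\theta=0$ and $\theta\circ a=0$, also for currents. By the projection formula and functoriality, $\theta(\Delta_!1)=0$. We claim that $\theta=0$.

For compact $B$, $\theta$ is a natural $K^0(B)$-linear map $K^0_c(X\times B)\to K^{-1}(B,\C/\Z)$. By homotopy invariance it extends to finite complexes, and then to pairs of finite complexes by collapsing the subcomplex. It commutes with external products, and hence with products by relative classes of the base.

Choose a closed smooth embedding $e:X\to\C^\ell$ with complex normal bundle complementary to $TX$, and a tubular neighbourhood $r:U\to X$. Let $x\in K^0_c(X\times B)$. Consider
$$z=(e\times\id)_!x\in K^0_c(U\times B),\qquad w=(\id\times r)^*\Delta_!1\ \text{ on }X\times U.$$
The class $z$ is a relative class of $(U_0,\partial U_0)\times B$ for some compact domain $U_0\subset U$. Hence $\theta(w\cdot z)=\theta(w)\cdot z=0$. On the other hand, $w\cdot z$ is the image of $x$ under the Gysin morphism of $(p,b)\mapsto(p,e(p),b)$. In $X\times\C^\ell\times B$, this embedding is isotopic to the zero section. So the extension by zero of $w\cdot z$ is the product of $x$ with the Bott class. By Bott periodicity $\theta(x)=0$, which proves the claim.

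Finally, Propositions 3 and 5 give $u=\pi_{an}\alpha(\Delta_*\cO_X)=\alpha(\cO_X)=1$ in $MK(X)$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $\Gamma:X\to X\times Y$ be the graph of $f$. Since $f$ is proper, Propositions 5, 6 and 3 give
$$\alpha(Rf_*\cF)=\pi_{an}\alpha(\Gamma_*\cF)=\pi_!\Gamma_!\alpha(\cF)=f_!\alpha(\cF).$$
The other assertions are in Proposition 2.
\end{proof}

\section{The integral formula on manifolds}
In this section, we pass from K-theory to cohomology without losing torsion. We use Wilson's theorem: the even spaces of the $\Omega$-spectrum of $MU$ have free integral homology, concentrated in even degrees (\cite{Wil}, \cite{RW}).

\begin{proof}[Proof of Theorem 3]
We may assume that $\Psi$ is homogeneous of degree $n$. Let first $f:X\to Y$ be any proper oriented smooth map of real relative dimension $2d$, with $Y$ oriented, and let $x\in\hK(X)$. Choose currents $\eta_\mu$ such that the classes
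$$k_\mu=f_*\mu(x,Tf)+a(\eta_\mu)\in\vH^{2(|\mu|-d)}(Y)$$
have smooth curvature. Here $\mu$ is evaluated on the rank and the classes $\hat c_i$. Then $y=f_!x+a(\sum q_\mu\eta_\mu)$ has the smooth curvature $\sum q_\mu R(k_\mu)$. By the hypothesis on $\Psi$, the differential character
$$e(f,x)=\Psi(\mathrm{rank}\,y,\hat c_1(y),\ldots;k_\mu)$$
is flat. So it lies in $\mathrm{Hom}(H_{2n-1}(Y,\Z),\C/\Z)$. We claim that it vanishes.

The construction commutes with pull-back by submersions. Apply it over $Y\times\R$ and use the homotopy invariance of flat classes. We find that $e(f,x)$ does not depend on the $\eta_\mu$ or on the connections, that it depends only on the topological class of $x$, and that it is invariant under cobordism.

Let $z\in H_{2n-1}(Y,\Z)$ be carried by the interior $Y_0$ of a compact domain. Over $Y_0$, the topological class of $x$ is $[E]-\ell$ for a bundle $E$ and an integer $\ell$. By the Pontryagin-Thom construction \cite{Qui}, cobordism classes of pairs $(f,E)$ are classified by the space of index $-2d$ of the spectrum $MU\wedge(\coprod_jBU(j))_+$. This spectrum is a wedge of even suspensions of $MU$. By Wilson's theorem, the classifying space has no odd homology.

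The classifying map of $Y_0$ therefore factors, up to homotopy, through a finite complex in which $z$ bounds. Replace this complex by a homotopy equivalent open set $Y'\subset\R^s$, and the map by a submersion $g:Y_0\times\R^s\to Y'$. The class on $Y'$ is represented by a pair $(f',E')$, whose pull-back by $g$ is cobordant to that of $(f,E)$. Hence
$$\langle e(f,x),z\rangle=\langle e(f',[E']-\ell),g_*z\rangle=0.$$
This proves the claim.

Now let $f$ be holomorphic and let $x$ represent $\alpha(\cF)$. We can choose $\eta_\mu\in\cW$. Then $k_\mu$ represents $f_*\mu(\cF,Tf)$ in \eqref{HD}. By Theorem 2, $y$ represents $\alpha(Rf_*\cF)$. So $e(f,x)=0$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary 1]
Apply Theorem 3 to $\Psi=(N\ch_n)(y)-\sum_{|\mu|=n+d}Nq_\mu\kappa_\mu$.

For the last assertion, we may assume $n+d\geq0$. Let $X$ be a product of projective spaces of dimension $n+d$, let $f:X\to\PP^n$ be constant, and take $\cF=\cO_X$. A formula with the polynomial $Q$ gives $N\int_X\Td_{n+d}=\int_XQ(\cO_X,TX)$. The Chern numbers are linearly independent on these manifolds \cite{Hir}. So $N\Td_{n+d}$ has integer coefficients, that is, $T_{n+d}\mid N$.
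\end{proof}

\section{Singular spaces}
In this section, we finish the proof of Theorem 1. Manifolds may now have components of different dimensions.

Let $Z$ be a complex space. Let $\cD'_\bullet(Z)$ be the complex of currents on $Z_{red}$, dual to the compactly supported forms which extend smoothly in local embeddings \cite{BH}. Let $F_k$ be the subcomplex of currents of bidimension $(p,q)$ with $p\leq k$. Let $\cS_\bullet(Z)$ be the complex of locally finite integral subanalytic chains. It computes Borel-Moore homology (Section 9.2 of \cite{KS}) and maps to currents by integration.

\begin{mydef}
The group $H^{BC}_{k,k}(Z,\Z)$ is the homology in degree $2k$ of the homotopy fibre of
$$\cS_\bullet(Z)\to\cD'_\bullet(Z)/F_k\oplus\cD'_\bullet(Z)/\overline{F_k}.$$
\end{mydef}

These groups are covariant for proper holomorphic maps, compatibly with restriction to open subsets. On a manifold, the inclusion of subanalytic chains into locally integral currents is a quasi-isomorphism. So in pure dimension $n$ we recover $H_{BC}^{n-k,n-k}(Z,\Z)$, with the push-forward of \cite{Wu}.

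On a non-compact space, a sheaf supported in an analytic subset need not be killed by any power of its ideal. D\'evissage holds nevertheless.

\begin{mylem}
Let $S\subset Z$ be a closed subspace.
\\
(1) $K_0S$ is the Grothendieck group of the coherent sheaves on $Z$ supported in the set $S$.
\\
(2) Let $p:Z'\to Z$ be proper and an isomorphism over $Z\smallsetminus S$, and let $S'=p^{-1}S$. Then $K_0Z$ is the push-out of $K_0S\leftarrow K_0S'\to K_0Z'$.
\end{mylem}
\begin{proof}
(1) Let $\cF=\cF^0\supset\cF^1\supset\cdots$ be a locally finite filtration by coherent subsheaves. The sheaves in the exact sequence
$$0\to\textstyle\bigoplus_{j\geq1}\cF^j\to\bigoplus_{j\geq0}\cF^j\to\mathrm{gr}\,\cF\to0$$
are coherent, so $[\cF]=[\mathrm{gr}\,\cF]$. If $\cF$ is supported in $S$, the powers of the ideal of $S$ give such a filtration for which $\mathrm{gr}\,\cF$ is an $\cO_S$-module. For two filtrations with this property, $\mathrm{gr}_1\mathrm{gr}_2\cF\cong\mathrm{gr}_2\mathrm{gr}_1\cF$. So the class of $\mathrm{gr}\,\cF$ in $K_0S$ is independent of the filtration. Induced filtrations show that it is additive, and it provides the inverse map.

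(2) Given $\cF$ on $Z$, choose a coherent sheaf $\cF'$ on $Z'$ and a morphism $\cF\to p_*\cF'$ which is an isomorphism outside $S$. In the push-out, put
$$\rho(\cF)=[\cF']-[\Cone(\cF\to Rp_*\cF')],$$
where the last class lies in $K_0S$ by (1). Every choice receives a morphism from the choice $p^*\cF$, with kernel and cokernel supported in $S'$. So $\rho(\cF)$ is well defined. For an exact sequence $0\to\cF_1\to\cF_2\to\cF_3\to0$, use $p^*\cF_2$, $p^*\cF_3$ and the kernel of the map between them. This shows that $\rho$ is additive.

The image of $\rho(\cF)$ in $K_0Z$ is $[\cF]$. If $\cF$ is supported in $S$, the choice $\cF'=0$ gives $\rho(\cF)=[\cF]$. If $\cG$ is a sheaf on $Z'$, the choice $\cG$ for $p_*\cG$ gives $\rho(Rp_*\cG)=[\cG]$. So $\rho$ is the required inverse.
\end{proof}

\begin{myprop}
Consider the category of complex spaces of dimension at most $m$ and proper maps. Let $\mathbf{H}$ be a covariant functor from it to abelian groups. Every natural transformation $K_0\to\mathbf{H}$ defined on manifolds extends uniquely to the whole category.
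\end{myprop}
\begin{proof}
Let $L(Z)$ be the colimit of the groups $K_0X$ over all proper maps $X\to Z$ from manifolds of dimension at most $m$. It is enough to show that $L(Z)\to K_0Z$ is bijective. We argue by induction on $\dim Z$. By Lemma 5 (1), we may assume $Z$ reduced. Let $S$ be its singular locus and $p:Z'\to Z$ a proper resolution which is an isomorphism outside $S$ \cite{Wlo}. Both $S$ and $S'=p^{-1}S$ have dimension less than $\dim Z$.

By Lemma 5 (2) and induction, $K_0Z$ is generated by direct images from manifolds of dimension at most $\dim Z$. This holds for every complex space.

By the induction hypothesis, $L=K_0$ on $Z'$, $S$ and $S'$. So Lemma 5 (2) gives a section $K_0Z\to L(Z)$, whose image $I$ is the sum of the images of $L(Z')$ and $L(S)$. It remains to show that $I$ contains the image of $K_0X$ for every proper map $g:X\to Z$ from a manifold. We use a second induction, on $\dim X$.

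The union of the components of $X$ which map into $S$ contributes to the image of $L(S)$. So we may assume that $g^{-1}S$ is nowhere dense. Let $X'$ be a resolution of the closure of $X\smallsetminus g^{-1}S$ in $X\times_ZZ'$. By Lemma 5 (2), $K_0X$ is generated by $K_0X'$ and $K_0(g^{-1}S)$. The first group maps into $I$, because $X'\to Z$ factors through $Z'$. The second is generated by direct images from manifolds of dimension less than $\dim X$, so it maps into $I$ as well.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Define $\tau^m_k$ on manifolds by (2), on each part of pure dimension. We check (1) for a proper map $f:X\to Y$ of manifolds of pure dimensions at most $m$. Put $d=\dim X-\dim Y$, $e=\dim Y-k$ and $N_j=T_{m-k}/T_j$. By the Whitney formula and the multiplicativity of $\Td$,
$$\tau^m_k(\cF)=\sum_{j=0}^{e+d}f^*(T_j\Td_j)(TY)\cdot(N_j\Phi_{e+d-j})(\cF,Tf),$$
where all the polynomials are integral. Apply $f_*$ and the projection formula. The terms with $j>e$ vanish for reasons of degree. For $j\leq e$, the integer $N_j$ is divisible by $T_{m-k-j}$. Since $m-k\geq\max(e,e+d)$, it is divisible by $(e-j)!$ and by $T_{e-j+d}$. Corollary 1 gives
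$$f_*\tau^m_k(\cF)=\sum_{j=0}^e(T_j\Td_j)(TY)\cdot(N_j\ch_{e-j})(Rf_*\cF)=\tau^m_k(Rf_*\cF).$$
Proposition 7 now gives existence and uniqueness for complex spaces. The last two assertions of the theorem hold on manifolds and are compatible with proper direct images. They follow in general, because direct images from manifolds generate $K_0Z$.
\end{proof}

\begin{myrem}
{\rm By uniqueness, $\tau_k^{m+1}=(T_{m+1-k}/T_{m-k})\,\tau_k^m$ on spaces of dimension at most $m$. So the classes $\tau^m_k/T_{m-k}$ do not depend on $m$ after tensoring with $\Q$. They form a Baum-Fulton-MacPherson transformation with values in rational Bott-Chern homology, for all proper maps of finite-dimensional complex spaces. On singular spaces our results concern homology only. We have not treated Chern classes of perfect complexes on such spaces, nor higher K-groups.}
\end{myrem}

\begin{thebibliography}{99}
\bibitem{BFM} P. Baum, W. Fulton, R. MacPherson, Riemann-Roch for singular varieties, Publ. Math. IH\'ES 45 (1975).
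\bibitem{BGV} N. Berline, E. Getzler, M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.
\bibitem{Ber} A. Berthomieu, Direct image for multiplicative and relative K-theories from transgression of the families index theorem, part 2, arXiv:math/0703916.
\bibitem{Bis} J.-M. Bismut, A local index theorem for non K\"ahler manifolds, Math. Ann. 284 (1989).
\bibitem{BGS} J.-M. Bismut, H. Gillet, C. Soul\'e, Complex immersions and Arakelov geometry, in \emph{The Grothendieck Festschrift I}, Birkh\"auser, 1990.
\bibitem{BSW} J.-M. Bismut, S. Shen, Z. Wei, \emph{Coherent sheaves, superconnections, and Riemann-Roch-Grothendieck}, Progr. Math. 347, Birkh\"auser, 2023.
\bibitem{Blo} J. Block, Duality and equivalence of module categories in noncommutative geometry, CRM Proc. Lecture Notes 50 (2010).
\bibitem{BH} T. Bloom, M. Herrera, De Rham cohomology of an analytic space, Invent. Math. 7 (1969).
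\bibitem{Bun} U. Bunke, Chern classes on differential K-theory, Pacific J. Math. 247 (2010).
\bibitem{BS} U. Bunke, T. Schick, Smooth K-theory, Ast\'erisque 328 (2009).
\bibitem{CHL} J. Chuang, J. Holstein, A. Lazarev, Maurer-Cartan moduli and theorems of Riemann-Hilbert type, Appl. Categ. Structures 29 (2021).
\bibitem{CS} D. Clausen, P. Scholze, Condensed mathematics and complex geometry, arXiv:2605.11731.
\bibitem{FL} D. Freed, J. Lott, An index theorem in differential K-theory, Geom. Topol. 14 (2010).
\bibitem{Fu} W. Fulton, \emph{Intersection theory}, Springer, 1984.
\bibitem{FG} W. Fulton, H. Gillet, Riemann-Roch for general algebraic varieties, Bull. Soc. Math. France 111 (1983).
\bibitem{GL} A. Gorokhovsky, J. Lott, A Hilbert bundle description of differential K-theory, Adv. Math. 328 (2018).
\bibitem{Gri} J. Grivaux, Chern classes in Deligne cohomology for coherent analytic sheaves, Math. Ann. 347 (2010).
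\bibitem{GrL} M. Gromov, H. B. Lawson, Positive scalar curvature and the Dirac operator on complete Riemannian manifolds, Publ. Math. IH\'ES 58 (1983).
\bibitem{Hao} N. Hao, D-bar spark theory and Deligne cohomology, arXiv:0808.1741.
\bibitem{HLZ} R. Harvey, H. B. Lawson, J. Zweck, The de Rham-Federer theory of differential characters and character duality, Amer. J. Math. 125 (2003).
\bibitem{HQ} K. B. Haus, G. Quick, Geometric pushforward in Hodge filtered complex cobordism and secondary invariants, preprint, 2023.
\bibitem{Hir} F. Hirzebruch, \emph{Topological methods in algebraic geometry}, Springer, 1966.
\bibitem{Kah} A. Kahle, Superconnections and index theory, J. Geom. Phys. 61 (2011).
\bibitem{Kar} M. Karoubi, Th\'eorie g\'en\'erale des classes caract\'eristiques secondaires, K-Theory 4 (1990).
\bibitem{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{Lev} R. Levy, The Riemann-Roch theorem for complex spaces, Acta Math. 158 (1987).
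\bibitem{Mar} N. Markarian, The Atiyah class, Hochschild cohomology and the Riemann-Roch theorem, J. London Math. Soc. 79 (2009).
\bibitem{MQ} V. Mathai, D. Quillen, Superconnections, Thom classes, and equivariant differential forms, Topology 25 (1986).
\bibitem{OTT} N. O'Brian, D. Toledo, Y. L. Tong, A Grothendieck-Riemann-Roch formula for maps of complex manifolds, Math. Ann. 271 (1985).
\bibitem{Pap} G. Pappas, Integral Grothendieck-Riemann-Roch theorem, Invent. Math. 170 (2007).
\bibitem{Qui} D. Quillen, Elementary proofs of some results of cobordism theory using Steenrod operations, Adv. Math. 7 (1971).
\bibitem{RW} D. Ravenel, W. S. Wilson, The Hopf ring for complex cobordism, J. Pure Appl. Algebra 9 (1977).
\bibitem{Sch} M. Schweitzer, Autour de la cohomologie de Bott-Chern, arXiv:0709.3528.
\bibitem{Wil} W. S. Wilson, The $\Omega$-spectrum for Brown-Peterson cohomology I, Comment. Math. Helv. 48 (1973).
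\bibitem{Wlo} J. W{\l}odarczyk, Resolution of singularities of analytic spaces, Proceedings of the G\"okova Geometry-Topology Conference 2008.
\bibitem{Wu} X. Wu, Intersection theory and Chern classes in Bott-Chern cohomology, arXiv:2011.13759.
\end{thebibliography}
\end{document}
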